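\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\LE}{\mathrm{LE}}
\newcommand{\Esc}{\mathrm{Esc}}
\newcommand{\Es}{\mathrm{Es}}

\begin{document}

\noindent{\LARGE BRANCH POINTS, DETERMINANTS}

\medskip
\noindent{\LARGE AND LOOP-ERASED WALKS}

\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

This paper proves an inequality for the branch points of a random spanning
tree and draws from it three results on loop-erased random walk.

\begin{itemize}
\item On every connected vertex-transitive graph with $n$ vertices, the
loop-erased walk between two distinct uniform points contains on average at
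least $\sqrt n$ vertices (Theorem \ref{BK}). A bound of this order was
conjectured by Benjamini and Kozma \cite{BK}. It had been obtained in
high-dimensional situations (cf \cite{BK}, \cite{Sc}, \cite{MNS}), which
exclude the three-dimensional torus.

\item The growth exponent $\beta$ of loop-erased walk in $\ZZ^3$ satisfies
$\beta\geq 3/2$ (Theorem \ref{beta}). The best earlier bounds known to us are
Lawler's, $1<\beta\leq 5/3$ (cf \cite{La99}, \cite{Sh}, \cite{HLS}).
Simulations give $\beta\approx1.624$ \cite{Wi2}.

\item Two independent loop-erased walks in $\ZZ^3$ intersect infinitely often,
almost surely (Theorem \ref{inter}). This answers, for $\ZZ^3$, a question of
Lyons, Peres and Schramm \cite{LPS}. The case of $\ZZ^4$ is due to Lawler
\cite{La98}.
\end{itemize}

The starting point is taken from Le Jan \cite{LJ}, where the laws of loops,
loop-erased paths and spanning trees are all read from the determinant of an
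energy form, by varying its conductances and its killing measure. Here we give
complex values to these parameters, and we pair the conductances of two
energies carried by different graphs. The operations on polynomials which this
requires are classical (cf \cite{LiSo}, \cite{BBL}, \cite{Wa}). Sections 2 to 5
deal with finite graphs. The remaining sections deal with $\ZZ^3$, and use two
estimates from \cite{Sh} and \cite{LS} which are stated in Section 6.

\section{Networks on finite spaces}

Notations: Graphs may have multiple edges but no self-loops. If $(c_f)$ is
indexed by edges and $F$ is a set of edges, $c^F=\prod_{f\in F}c_f$. If
$(\kappa_x)$ is indexed by vertices and $A$ is a set of vertices,
$\kappa^A=\prod_{x\in A}\kappa_x$ and $\kappa(A)=\sum_{x\in A}\kappa_x$.

\subsection{Energy and determinant}

On a finite graph $H$, conductances $c$ and a killing measure $\kappa$ define
the energy
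\[
e(z)=\sum_{f=\{x,y\}}c_f\,|z^x-z^y|^2+\sum_x\kappa_x|z^x|^2
=\langle Mz,\overline z\rangle ,
\]
where $M=M(c,\kappa)$ is a symmetric matrix indexed by the vertices and linear
in $(c,\kappa)$. We regard $\mathcal D_H(c,\kappa)=\det M$ as a polynomial in
all these parameters. It is the inverse of the partition function $\mathcal
Z_e$ of \cite{LJ}. The matrix-tree theorem, applied after joining each $x$ to
a cemetery point by an edge of conductance $\kappa_x$, gives
\begin{equation}\label{forest}
\mathcal D_H(c,\kappa)=\sum_F c^F\prod_{K}\kappa(K).
\end{equation}
Here $F$ runs over the acyclic sets of edges of $H$, and $K$ over the connected
components of $F$, isolated vertices included.

\subsection{Spanning trees}

A \textsl{network} is a finite connected graph $\Gamma$, with vertex set $X$
and positive conductances $C$. Its random spanning tree $\Upsilon$ takes the
value $T$ with probability proportional to $C^T$. If $\delta_a$ is the unit
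mass at a vertex $a$, only spanning trees contribute to $\mathcal
D_\Gamma(c,\delta_a)$. Hence, for variables $w=(w_f)$,
\begin{equation}\label{gen}
\EE(w^\Upsilon)=\frac{\mathcal D_\Gamma(Cw,\delta_a)}
{\mathcal D_\Gamma(C,\delta_a)} .
\end{equation}

We write $[x,y]$ for the set of vertices of the path joining $x$ to $y$ in
$\Upsilon$, endpoints included. This path is distributed as the chronological
loop erasure of the Markov chain with conductances $C$, started at $x$ and
stopped at $y$ (\cite{Pe}, \cite{Wi}). For any $a,b,c$, the three paths
$[a,b]$, $[a,c]$, $[b,c]$ have exactly one common vertex. We call it the
\textsl{branch point} $m(a,b,c)$.

\section{Complex energies}

\subsection{Stable polynomials}

A real polynomial is \textsl{stable} if it does not vanish when all its
variables have positive imaginary part. Let $\mathcal S$ be the class of
polynomials which are stable or identically zero. It is clearly closed under
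products and under identification of variables. By the theorems of
Gauss--Lucas and Hurwitz, it is also closed under partial differentiation and
under the substitution of a real number for a variable (cf \cite{Wa},
Lemma 2.4).

If all $c_f$ and $\kappa_x$ have positive imaginary part, then
$\operatorname{Im}e(z)>0$ for every $z\neq0$, so $M$ is invertible. Thus
$\mathcal D_H$ is stable. By (\ref{gen}), so is $\EE(w^\Upsilon)$. Both facts
are well known (cf \cite{BBL}).

\subsection{Pairing of conductances}

Let $R=R_{00}+R_{10}c+R_{01}w+R_{11}cw$ belong to $\mathcal S$, where $c$ and
$w$ are single variables and the $R_{ij}$ are polynomials in other variables.
As $c\mapsto-1/c$ preserves the upper half plane,
\[
c\,R(c,-1/c)=R_{10}c^2+(R_{00}-R_{11})c-R_{01}
\]
belongs to $\mathcal S$. Differentiating in $c$ and setting $c=0$, we find that
$R_{00}-R_{11}\in\mathcal S$. This is a form of the lemma of Lieb and Sokal
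\cite{LiSo}.

Now let $H$ be any graph whose edges are identified with those of $\Gamma$.
Apply this operation to the stable polynomial $\mathcal
D_H(c,\kappa)\,\EE(w^\Upsilon)$, once for each pair $(c_f,w_f)$. A monomial
$c^Fw^T$ is sent to $(-1)^{|T|}$ if $F=T$, and to $0$ otherwise. All spanning
trees have $|X|-1$ edges, so the sign is constant. From (\ref{forest}) we
obtain

\begin{proposition}\label{pair}
Suppose that every spanning tree of $\Gamma$ is acyclic in $H$. Then the
polynomial $\EE(\prod_K\kappa(K))$, where $K$ runs over the components of
$\Upsilon$ in $H$, is stable.
\end{proposition}

This polynomial is an expected characteristic polynomial, of the kind studied
in \cite{MSS} for independent vectors and in \cite{AOG} for strongly Rayleigh
measures, and its stability comes from the same mechanism. What matters for us
is the choice of $H$.

\section{Branch points}

Fix $o\in X$. The \textsl{blocks} of $\Upsilon$ at $o$ are the singleton
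$\{o\}$ and the components left when $o$ is deleted from $\Upsilon$. They form
a random partition of $X$. For $A\subseteq X$, let $p_o(A)$ be the probability
that no two points of $A$ are in the same block, and set
\[
\Phi_o(\kappa)=\EE\Big(\prod_{B\text{ block}}(1+\kappa(B))\Big)
=\sum_{A\subseteq X}p_o(A)\,\kappa^A .
\]
For distinct points $a,b,c$, one of which may be $o$,
\begin{equation}\label{coef}
p_o(a)=1,\qquad p_o(a,b)=\PP(o\in[a,b]),\qquad p_o(a,b,c)=\PP(m(a,b,c)=o).
\end{equation}

Let $H$ be obtained from $\Gamma$ by splitting $o$: each edge $f$ incident to
$o$ receives its own endpoint $o_f$, of degree one. Spanning trees of $\Gamma$
remain acyclic in $H$. Each component of $\Upsilon$ in $H$ contains exactly one
of the vertices $o_f$. If $f\in\Upsilon$, this component consists of $o_f$ and
the block attached to $o$ by $f$. If $f\notin\Upsilon$, it is $\{o_f\}$.
Therefore, if we set $\kappa_{o_f}=1$ for all $f$ in Proposition \ref{pair} and
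multiply by $1+\kappa_o$, we get $\Phi_o$. Since $\Phi_o(0)=1$, we have proved

\begin{theorem}\label{stable}
For every network and every vertex $o$, the polynomial $\Phi_o$ is stable.
\end{theorem}

\begin{corollary}\label{branch}
For all vertices $o,a,b,c$ of a network,
\[
\PP(m(a,b,c)=o)\leq\PP(o\in[a,b])\;\PP(o\in[a,c]).
\]
\end{corollary}

Proof: If two of $a,b,c$ coincide, the branch point is that vertex, and it
belongs to both paths. Otherwise, differentiate $\Phi_o$ in $\kappa_a$, and set
to zero all variables except $s=\kappa_b$ and $t=\kappa_c$. We get the stable
polynomial $1+ps+qt+rst$, with $p=p_o(a,b)$, $q=p_o(a,c)$, $r=p_o(a,b,c)$. If
$r>pq$, it vanishes at $s=i$, $t=-(1+pi)/(q+ri)$, although
$\operatorname{Im}t=(r-pq)/(q^2+r^2)>0$. Hence $r\leq pq$. (This is the
Rayleigh inequality for stable polynomials, cf \cite{BBL}.) \hfill$\square$

\section{Transitive graphs}

Let $n=|X|\geq3$. Denote by $b(o)$ the probability that $o$ lies on the path of
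$\Upsilon$ between a uniform pair of distinct vertices. Denote by $t(o)$ the
probability that $o$ is the branch point of a uniform triple of distinct
vertices. The pair and the triple are independent of $\Upsilon$.

By Theorem \ref{stable}, $\Phi_o(s,\dots,s)=\sum_ka_ks^k$ has only real roots.
Its degree is at most $n$ and $a_0=1$, so it can be written
$\prod_{i=1}^n(1+\lambda_is)$ with real $\lambda_i$. Newton's inequality gives
\[
\bigg(\frac{a_2}{\binom n2}\bigg)^2\geq\frac{a_1}{n}\cdot\frac{a_3}{\binom n3}.
\]
By (\ref{coef}) this says that $b(o)^2\geq t(o)$. Every triple has exactly one
branch point, so $\sum_ot(o)=1$. Consequently, on every network with at least
three vertices,
\begin{equation}\label{l2}
\sum_{o\in X}b(o)^2\geq1 .
\end{equation}

The mean number of vertices on the path is $L=\sum_ob(o)$. If the automorphisms
of the network act transitively on $X$, then $b(o)=L/n$ for all $o$, and
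(\ref{l2}) becomes $L^2\geq n$. The case $n=2$ being trivial, we obtain

\begin{theorem}\label{BK}
On a vertex-transitive network with $n\geq2$ vertices, the loop-erased random
walk between a uniform pair of distinct vertices has on average at least
$\sqrt n$ vertices. In particular, the expected diameter of $\Upsilon$ is at
least $\sqrt n-1$.
\end{theorem}

\begin{remark}
On the complete graph $L\sim\sqrt{\pi n/2}$, so the order is optimal. The
example of a binary tree shows that transitivity cannot simply be dropped. On
the torus $(\ZZ/N\ZZ)^3$ the theorem gives $L\geq N^{3/2}$.
\end{remark}

\section{Self-avoiding paths in the cubic lattice}

From now on $S$ and $S'$ are independent simple random walks on $\ZZ^3$,
started at $0$ unless otherwise stated. We write $\LE$ for loop erasure and set
\[
\gamma=\LE(S[0,\infty)),\qquad u(x)=\PP(x\in\gamma).
\]
For a path $\xi$, $|\xi|$ is its number of steps, and $\xi_r$ is $\xi$ stopped
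at its first vertex at distance at least $r$ from its starting point. Closed
Euclidean balls are denoted $B(x,r)$. The signs $\lesssim$, $\gtrsim$, $\asymp$
denote inequalities up to absolute constants.

\subsection{Random walk estimates}

Let $G^D$ be the Green function of the walk killed on leaving $D$, and
$G=G^{\ZZ^3}$. For a finite set $K$, put
\[
h_K(v)=\PP^v(S[0,\infty)\cap K=\emptyset),\qquad
\Esc_K(v)=\PP^v(S[1,\infty)\cap K=\emptyset).
\]
The function $h_K$ is harmonic off $K$ and subharmonic everywhere. For
$v,v'\in K$, let $J_K(v,v')=J_K(v',v)$ be the probability that the walk from
$v$ first returns to $K$ at $v'$.

We use the following classical facts, for $r\geq1$ (cf \cite{LL}, Chapters 4
and 6).
\begin{itemize}
\item $G(x,y)\asymp(1+|x-y|)^{-1}$, and $\sum_{v\in B}\Esc_B(v)\lesssim r$ for
a ball $B$ of radius $r$.
\item The walk from $v$ hits $B(x,r)$ with probability $\lesssim r/|v-x|$. This
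probability is bounded away from $1$ if $v\notin B(x,2r)$.
\item (Harnack) A nonnegative function harmonic on $B(x,2r)$ takes comparable
values on $B(x,r)$.
\item Started at the centre, the walk leaves a ball of radius $r$ at any given
point with probability $\lesssim r^{-2}$. Averaging over radii, a nonnegative
subharmonic $h$ satisfies $h(v)\lesssim r^{-3}\sum_{v'\in B(v,2r)}h(v')$.
\end{itemize}
By the second fact, if $v\in K\subseteq B(x,2r)$ and $\tau$ is the exit time
from $B(x,4r)$,
\begin{equation}\label{esc}
\PP^v(S[1,\tau]\cap K=\emptyset)\lesssim\Esc_K(v).
\end{equation}

\subsection{Determinantal weights}

Give a walk of $k$ steps the weight $6^{-k}$. For a self-avoiding path $\xi$ in
$D$, the walks in $D$ whose loop erasure is $\xi$ have total weight
\[
W^D(\xi)=6^{-|\xi|}\det(G^D|_{\xi\times\xi})
\]
(\cite{LJ}; see also \cite{LL}, Chapter 9). We write $W$ when $D=\ZZ^3$. This
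weight is invariant under reversal of $\xi$, and its sum over paths from $x$ to
$y$ is $G^D(x,y)$. If $\eta$ goes from $0$ to $a$, a last exit decomposition
at $a$ gives
\begin{equation}\label{begin}
\PP(\gamma\text{ begins with }\eta)=W(\eta)\,\Esc_\eta(a).
\end{equation}

The logarithm of $\det(G^D|_{K\times K})$ is the loop measure of the nontrivial
loops in $D$ which meet $K$. Hence this determinant increases with $D$, and for
disjoint $K,K'$,
\begin{equation}\label{fact}
\det(G|_{K\cup K'})=\det(G|_K)\det(G^{K^c}|_{K'})\leq\det(G|_K)\det(G|_{K'}),
\end{equation}where $G|_K$ abbreviates $G|_{K\times K}$. For distinct $v,v'\in K$, summing
over the self-avoiding paths $\xi$ from $v$ to $v'$ whose interior vertices
avoid $K$, we deduce
\begin{equation}\label{sum}
\sum_\xi6^{-|\xi|}\det(G|_{K\cup\xi})=\det(G|_K)\,J_K(v,v').
\end{equation}

These identities decouple the two ends of a path (compare \cite{BM}). Denote by
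$\xi^*$ the reversal of $\xi$.

\begin{proposition}\label{ends}
Let $s=|x-y|>0$ and let $r,r'$ be integers in $[0,s/20]$. For all paths
$\sigma,\sigma'$,
\[
\sum_{\xi:x\to y,\ \xi_r=\sigma,\ \xi^*_{r'}=\sigma'}W(\xi)\lesssim
\frac1s\,\PP(x+\gamma_r=\sigma)\,\PP(y+\gamma_{r'}=\sigma').
\]
\end{proposition}

Proof: We may assume the sum is not empty. Then $\sigma\subseteq B(x,2r)$ and
$\sigma'\subseteq B(y,2r')$ are disjoint. Let $v,v'$ be their final vertices.
By (\ref{sum}) and (\ref{fact}), the sum is at most
$W(\sigma)W(\sigma')J_{\sigma\cup\sigma'}(v,v')$.

Cut a walk from $v$ to $v'$ at its first exit from $B(x,4r)$ and, reading it
backwards, at its first exit from $B(y,4r')$. The two cut points are at
distance at least $s/2$, so the middle pieces have total weight $\lesssim1/s$.
With (\ref{esc}), this gives
\[
J_{\sigma\cup\sigma'}(v,v')\lesssim s^{-1}\Esc_\sigma(v)\Esc_{\sigma'}(v').
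\]
(If $r$ or $r'$ is zero, no cut is made at that end, and the corresponding
escape probability is a positive constant.) Now use (\ref{begin}).
\hfill$\square$

\subsection{Escape probabilities}

Let $\tau_n$ and $\tau'_n$ be the exit times of $S$ and $S'$ from
$U_n=\{z:|z|<n\}$. Shiraishi \cite{Sh} proved the existence of the growth
exponent
\[
\beta=\lim_{n\to\infty}\frac{\log\EE|\LE(S[0,\tau_n])|}{\log n}\in(1,5/3].
\]
Set $\alpha=2-\beta\in[1/3,1)$. Let $\Es(m,n)$ be the probability that
$S'[0,\tau'_n]$ avoids the part of $\LE(S[0,\tau_n])$ which follows its last
visit to $U_m$. The two estimates we borrow are
\begin{equation}\label{in1}
\Es(m,n)\asymp(m/n)^\alpha\qquad(1\leq m\leq n),
\end{equation}
\begin{equation}\label{in2}
\EE|\gamma_n|\asymp\EE|\LE(S[0,\tau_n])|\asymp n^\beta .
\end{equation}
See \cite{LS}, Corollary 1.3, together with \cite{Sh} for the infinite path
$\gamma$ (cf also \cite{ACHS}). We shall use (\ref{in1}) in the following form.

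\begin{proposition}\label{avoid}
For $n\geq1$ and $v\in\ZZ^3$, $\EE(h_{\gamma_n}(v))\lesssim(|v|/n)^\alpha$. For
$n\geq0$, $\EE(\Esc_{\gamma_n}(0))\lesssim(1+n)^{-\alpha}$.
\end{proposition}

Proof: We may assume $1\leq|v|<n/8$. Build the wired spanning forest of $\ZZ^3$
by Wilson's algorithm rooted at infinity, starting with $0$ and then $v$. If
the walk from $v$ avoids $\gamma_n$, then $0$ and $v$ are not connected by
edges of the forest inside $U_n$. This is a decreasing event. On the edges
inside $U_n$, the forest stochastically dominates the spanning tree of $U_n$
with wired boundary (for these facts see \cite{BLPS}, Sections 4 and 5).

By Wilson's algorithm in $U_n$, it follows that $\EE(h_{\gamma_n}(v))$ is at
most the probability that a walk from $v$ leaves $U_n$ without hitting
$\LE(S[0,\tau_n])\cap U_n$. The two walks leave $U_n$ at the same vertex with
probability $O(n^{-2})$. Apart from this event, the walk from $v$, stopped on
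leaving $U_n$, must avoid the part of $\LE(S[0,\tau_n])$ following its last
visit to $U_{4|v|}$. Given $S$, the probability of avoiding this part is a
harmonic function of the starting point on $B(0,2|v|)$. By Harnack's
inequality,
\[
\EE(h_{\gamma_n}(v))\lesssim\Es(4|v|,n)+n^{-2}\lesssim(|v|/n)^\alpha .
\]
The second assertion follows by averaging over the neighbours $v$ of $0$.
\hfill$\square$

\section{The growth exponent}

Fix $y,z,o\in\ZZ^3$. Apply Corollary \ref{branch} to $U_n$ with its exterior
wired to a single vertex $\Delta$, taking $(a,b,c)=(\Delta,y,z)$. In Wilson's
algorithm, $m(\Delta,y,z)$ is the point where an independent walk from $z$
first hits the loop-erased walk from $y$ to $\Delta$. By transience, on any
finite set, the loop erasure of a walk stopped on leaving $U_n$ coincides for
large $n$ with the loop erasure of the infinite walk. Fatou's lemma therefore
gives
\[
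\PP(z+S'\text{ first hits }y+\gamma\text{ at }o)\leq u(o-y)\,u(o-z).
\]
The walk $z+S'$ hits $y+\gamma$ almost surely, since the uniform spanning
forest of $\ZZ^3$ is connected (\cite{Pe}; see also \cite{LPS}). Summing over
$o$,
\[
\sum_ou(o-y)\,u(o-z)\geq1\qquad\text{for all }y,z .
\]
If $u$ were square summable, the left side would tend to $0$ as
$|y-z|\to\infty$. Hence
\begin{equation}\label{div}
\sum_xu(x)^2=\infty .
\end{equation}

On the other hand, for $x\neq0$, (\ref{begin}) gives $u(x)=\sum_{\xi:x\to0}
W(\xi)\Esc_\xi(x)$. Bound $\Esc_\xi(x)$ by $\Esc_{\xi_r}(x)$, with
$r=\lfloor|x|/20\rfloor$, and apply Proposition \ref{ends} (with $r'=0$) and
Proposition \ref{avoid}. This recovers the known upper bound
\begin{equation}\label{one}
u(x)\lesssim\varphi(x),\qquad\text{where }
\varphi(x)=(1+|x|)^{-1-\alpha}=(1+|x|)^{\beta-3}.
\end{equation}
By (\ref{div}), $\varphi$ is not square summable on $\ZZ^3$, which means that
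$2(3-\beta)\leq3$. Taking (\ref{in2}) into account, we have proved

\begin{theorem}\label{beta}
The growth exponent of loop-erased random walk in $\ZZ^3$ satisfies
$\beta\geq3/2$. Moreover $\EE|\LE(S[0,\tau_n])|\geq cn^{3/2}$ for some $c>0$
and all $n\geq1$.
\end{theorem}

\begin{remark}
The scaling limit of the walk has Hausdorff dimension $\beta$ \cite{Sh2}, which
therefore lies in $[3/2,5/3]$. The uniform spanning tree of $\ZZ^3$ has
spectral dimension $6/(3+\beta)$ \cite{ACHS}, which is therefore at most the
mean-field value $4/3$.
\end{remark}

\section{Intersections of two loop-erased walks}

By (\ref{div}), two independent copies of $\gamma$ have an infinite expected
number of common points. To reach an almost sure statement we need a two-point
bound which is sharp up to constants, because $\beta=3/2$ has not been
excluded. Bounds of this kind, and the decompositions used below, appear in
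\cite{BM}, \cite{SS}, \cite{Sh2} and \cite{HLS}. We derive the versions we
need, valid down to the lattice scale, from Section 6.

\subsection{Visits to a ball}

\begin{proposition}\label{ball}
For $x\neq0$ and $s\geq1$,
$\PP(\gamma\cap B(x,s)\neq\emptyset)\lesssim(s/|x|)^{1+\alpha}$.
\end{proposition}

Proof: We may assume $s\leq|x|/100$. Put $B=B(x,s)$. For $w\in B$, let $\xi$ be
a random self-avoiding path from $w$ to $0$ with law $W/G(w,0)$. For $t\geq1$,
let $\zeta^t$ be the part of $\xi$ starting at its last vertex in $B(w,t)$, and
set
\[
f_w(t)=\EE(h_{\zeta^t}(w)).
\]

\textsl{Step 1: reduction to $f_w$.} Decompose $S$ at its last visit to $B$,
at a point $w$. If $\gamma$ meets $B$, the future of the walk must avoid the
loop erasure of the past up to the first entrance of that loop erasure into
$B$. Otherwise all its points in $B$ would be erased. Reversing the loop
erasure of the past, we get
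\[
\PP(\gamma\cap B\neq\emptyset)\leq\sum_{w\in B}G(w,0)\,
\EE\big(\Esc_{B\cup\zeta^{12s}}(w)\big).
\]
Stop the walk from $w$ when it leaves $B(w,4s)$. Since $B\subseteq B(w,2s)$ and
$h_{\zeta^{12s}}$ is harmonic on $B(w,10s)$, (\ref{esc}) and Harnack's
inequality give $\Esc_{B\cup\zeta^{12s}}(w)\lesssim\Esc_B(w)h_{\zeta^{12s}}(w)$.
Therefore
\[
\PP(\gamma\cap B\neq\emptyset)\lesssim\frac s{|x|}\max_{w\in B}f_w(12s).
\]
It remains to show that $f_w(t)\lesssim(t/|w|)^\alpha$. Let $\Lambda\geq1$ be a
constant to be chosen, put $k=\Lambda t$, and suppose that $4k<|w|$. Let
$\mathcal A$ be the event that $\xi$ stays in $B(w,k)$ until its last visit to
$B(w,t)$. The constants in the next two steps do not depend on $\Lambda$.

\textsl{Step 2: the event $\mathcal A$.} On this event
$\xi\subseteq\zeta^t\cup B(w,k)$. Let $\Sigma$ be the outer boundary of
$B(w,2k)$, and $m=\max_\Sigma h_{\zeta^t}$. By subharmonicity, $h_{\zeta^t}\leq
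m$ on $B(w,k)$. For $v\in\Sigma$, distinguishing whether the walk hits
$B(w,k)$, we obtain
\[
h_{\zeta^t}(v)\leq h_\xi(v)+(1-c)m
\]
with an absolute constant $c>0$. Hence
\[
h_{\zeta^t}(w)\leq m\lesssim\max_\Sigma h_\xi\lesssim
k^{-3}\sum_{v\in B(w,5k)}h_\xi(v).
\]
Bound $h_\xi$ by $h_{\xi_r}$, with $r=\lfloor|w|/20\rfloor$. Propositions
\ref{ends} and \ref{avoid} then give
$\EE(h_{\zeta^t}(w)1_{\mathcal A})\lesssim(k/|w|)^\alpha$.

\textsl{Step 3: the complement of $\mathcal A$.} Condition on $\zeta^{4k}$, let
$b$ be its first vertex, and let $D$ be the complement of
$\zeta^{4k}\setminus\{b\}$. By (\ref{fact}), the part of $\xi$ from $w$ to $b$
has conditional law $W^D/G^D(w,b)$. It is thus the loop erasure of a walk from
$w$ to $b$ in $D$, chosen according to its weight. If $\mathcal A$ fails, this
walk leaves $B(w,k)$ and later hits $B(w,t)$. Such walks have total weight
\[
\lesssim\frac tk\max_{v\in B(w,t)}G^D(v,b)\lesssim\frac1\Lambda G^D(w,b),
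\]
because $G^D(\cdot,b)$ is harmonic on $B(w,2k)$. As $h_{\zeta^t}\leq
h_{\zeta^{4k}}$, we get $\EE(h_{\zeta^t}(w)1_{\mathcal
A^c})\lesssim f_w(4k)/\Lambda$.

\textsl{Step 4: conclusion.} Let $Q=\sup_{t\geq1}(|w|/t)^\alpha f_w(t)$, which
is finite. Using Steps 2 and 3 when $4\Lambda t<|w|$, and $f_w\leq1$ otherwise,
\[
Q\leq C\Lambda^\alpha+C\Lambda^{\alpha-1}Q
\]
for an absolute constant $C$. Since $\alpha<1$, we can fix $\Lambda$ with
$C\Lambda^{\alpha-1}\leq1/2$. Then $Q\lesssim1$. \hfill$\square$

\subsection{Visits to two points}

\begin{proposition}\label{two}
For all $x,y\in\ZZ^3$,
$\PP(x,y\in\gamma)\lesssim(\varphi(x)+\varphi(y))\,\varphi(x-y)$.
\end{proposition}

Proof: By (\ref{one}) we may assume that $0,x,y$ are distinct. By symmetry it
suffices to treat the event $\mathcal V$ that $\gamma$ visits $x$ and later
$y$. Put $s=|x-y|$.

Let $\eta$ be a self-avoiding path from $0$ to a point $a$, containing neither
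$x$ nor $y$. Apply (\ref{begin}) to a path made of $\eta$, a piece from $a$ to
$x$, and a piece $\xi$ from $x$ to $y$. Drop the middle piece from the escape
probability, and sum over it by (\ref{sum}). Using (\ref{fact}), we obtain
\[
\PP(\mathcal V,\ \gamma\text{ begins with }\eta)\leq
W(\eta)\sum_{\xi:x\to y,\ \xi\cap\eta=\emptyset}
W(\xi)\,J_{\eta\cup\xi}(x,a)\,\Esc_{\eta\cup\xi}(y).
\]
Let $g(v)$ be the probability that the walk from $v$ first hits $\eta$ at $a$,
and set
\[
r=\Big\lfloor\frac{\min(s,\operatorname{dist}(x,\eta))}{20}\Big\rfloor,\qquad
r'=\Big\lfloor\frac{\min(s,\operatorname{dist}(y,\eta))}{20}\Big\rfloor .
\]
Both $g$ and $h_\eta$ are harmonic off $\eta$. Stopping the walks when they
leave $B(x,4r)$ and $B(y,4r')$, we get from (\ref{esc}) and Harnack's
inequality
\[
J_{\eta\cup\xi}(x,a)\lesssim\Esc_{\xi_r}(x)\,g(x),\qquad
\Esc_{\eta\cup\xi}(y)\lesssim\Esc_{\xi^*_{r'}}(y)\,h_\eta(y).
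\]
These bounds are trivial when $r=0$ or $r'=0$ respectively. Propositions
\ref{ends} and \ref{avoid} now yield
\begin{equation}\label{eta}
\PP(\mathcal V,\ \gamma\text{ begins with }\eta)\lesssim
\frac{W(\eta)\,g(x)\,h_\eta(y)}{s\,(1+r)^\alpha(1+r')^\alpha}.
\end{equation}

Suppose first that $s\geq|x|/10$, so that $|y|\leq11s$. Take $\eta$ reduced to
the point $0$. Then $g(x)\lesssim1/|x|$, $1+r\asymp|x|$ and $1+r'\asymp|y|$, so
$\PP(\mathcal V)\lesssim|x|^{-1-\alpha}s^{-1}|y|^{-\alpha}$. If $|y|\geq s/2$,
this is $\lesssim\varphi(x)\varphi(x-y)$. Otherwise $|x|\geq s/2$, and it is
$\lesssim\varphi(y)\varphi(x-y)$.

Suppose now that $s<|x|/10$. Take for $\eta$ a possible value of $\gamma$
stopped on entering $B(x,5s)$. It stays at distance at least $4s$ from $x$, so
$r=r'=\lfloor s/20\rfloor$. Let $B=B(x,s)$, and let
$q=\sum_{w\in B}J_{\eta\cup B}(a,w)$ be the probability that the walk from $a$
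reaches $B$ before returning to $\eta$. By Harnack's inequality,
\[
\Esc_\eta(a)\geq q\min_Bh_\eta\gtrsim q\,h_\eta(y).
\]
Decomposing at the last visit to $B$ before hitting $\eta$,
\[
g(x)=\sum_{w\in B}G^{\eta^c}(x,w)\,J_{\eta\cup B}(w,a)\lesssim q/s ,
\]
since only points with $|w-x|>s-1$ contribute. So $g(x)h_\eta(y)\lesssim
\Esc_\eta(a)/s$. Insert this in (\ref{eta}), use (\ref{begin}), and sum over
$\eta$. By Proposition \ref{ball},
\[
\PP(\mathcal V)\lesssim s^{-2-2\alpha}\,\PP(\gamma\cap B(x,5s)\neq\emptyset)
\lesssim|x|^{-1-\alpha}s^{-1-\alpha},
\]
as required. \hfill$\square$

\subsection{Second moment and zero-one law}

\begin{theorem}\label{inter}
The loop erasures of two independent simple random walks on $\ZZ^3$, with
arbitrary starting points, have infinitely many common points almost surely.
\end{theorem}

Proof: Start both walks at $0$, and let $N_R$ be the number of common points of
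their loop erasures in $B(0,R)$. Put $I(R)=\sum_{|x|\leq2R}\varphi(x)^2$. By
Proposition \ref{two},
\[
\EE(N_R^2)=\sum_{x,y\in B(0,R)}\PP(x,y\in\gamma)^2\lesssim I(R)^2 .
\]

By (\ref{in2}) and (\ref{one}), $\sum_{|x|\leq r}u(x)\asymp r^\beta$ for
$r\geq1$. So there is an absolute $\varepsilon\in(0,1)$ such that
$\sum_{\varepsilon r<|x|\leq r}u(x)\gtrsim r^\beta$ whenever
$r\geq1/\varepsilon$. The Cauchy--Schwarz inequality gives $\sum_{\varepsilon
r<|x|\leq r}u(x)^2\gtrsim r^{2\beta-3}$. Summing over the radii
$r=\varepsilon^jR\geq1/\varepsilon$, we find for large $R$
\[
\EE(N_R)=\sum_{|x|\leq R}u(x)^2\gtrsim I(R).
\]
By the Paley--Zygmund inequality, $\PP(N_R\geq\EE(N_R)/2)$ is bounded away from
zero. By (\ref{div}), $\EE(N_R)\to\infty$. The intersection is therefore
infinite with positive probability.

Almost surely, $S$ has infinitely many cut times, that is, times $t$ with
$S[0,t]\cap S[t+1,\infty)=\emptyset$ \cite{La96}. Replace a finite initial
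piece of $S$ by any finite walk with the same endpoint. By transience, all
sufficiently late cut times of $S$ still cut the new path. After such a time
$t$, both loop erasures continue as $\LE(S[t+1,\infty))$. So they differ by
finitely many points.

It follows that, up to a null set, the event of an infinite intersection is
invariant under finite permutations of the pairs of increments of $(S,S')$. By
the Hewitt--Savage law it has probability one. Finally, condition $S$ and $S'$
to begin with fixed paths ending at $y$ and $z$, and delete these initial
pieces. The same observation gives the result for walks started at $y$ and $z$.
\hfill$\square$

\medskip

The argument does not decide whether $\beta>3/2$. Nor does it answer the
question of \cite{LPS} for arbitrary transient Markov chains. Corollary
\ref{branch} holds on every network, but the second moment estimate uses the
geometry of $\ZZ^3$.

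\end{document}
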